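\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\Sb}{\mathbb S_\beta}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\e}{\varepsilon}
\newcommand{\pv}{\mathrm{p.v.}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Bulk universality of repulsive particle systems without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider particles on the real line in an external field $Q$, with a pair
interaction $\varphi$ that vanishes to order $\beta>0$ at the origin. G\"otze and
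Venker conjectured that the local correlations in the bulk are those of the
$\beta$-ensembles. This was known for analytic interactions in sufficiently convex
analytic fields, and for $\beta\ne2$ only in an averaged sense. We prove the
conjecture for all $\beta>0$, with locally uniform convergence of all correlation
functions at a fixed point. Apart from a growth condition, we assume only that
$t\varphi'(t)/\varphi(t)$ is H\"older continuous and that $Q'$ is H\"older
continuous near that point. If the energy has several minimizers, the limit is a
mixture of $\Sine$ processes. Some smoothness is necessary: for every $\beta>2$ we
construct a perturbation of the logarithmic interaction, H\"older continuous of
every order below one, for which the limiting density is unique and smooth but
universality fails.
\end{abstract}

\subjclass[2020]{Primary 60B20, 15B52; secondary 82B21, 60G55}
\keywords{Universality, repulsive particles, $\Sine$ process, loop equations, DLR equations}
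\maketitle

\section{Introduction and main results}

The eigenvalue statistics of random matrices are observed in many systems that do not
come from a matrix. G\"otze and Venker \cite{GV} proposed an explanation: for particles
on a line, the local statistics should be determined by a single number, the order to
which the joint density vanishes when two particles meet. In this article we prove
their conjecture, and we examine how much smoothness it requires.

We begin with the $\beta$-ensembles. For $\beta>0$ and a continuous function $Q$ which
grows fast enough, these are the probability densities on $\R^N$ proportional to
\begin{equation}\label{beta}
 \prod_{i<j}|x_i-x_j|^\beta\, e^{-N\sum_jQ(x_j)} .
\end{equation}
The $k$th \emph{correlation function} $\rho_N^k$ of a symmetric probability density on
$\R^N$ is its $k$-dimensional marginal density. We use the same symbol for a measure
and its density. For \eqref{beta}, $\rho_N^1$ converges weakly to the equilibrium
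measure $\mu$. Valk\'o and Vir\'ag \cite{VV} showed that for quadratic $Q$ and
$\mu(a)>0$ the points $N\mu(a)(x_j-a)$ converge in law to a stationary point process
of intensity one, called $\Sine$. Let $\Sb^k$ be the density of its $k$th factorial
moment measure. Our proof will show that $\Sb^k$ can be chosen continuous; see
\cite{AN} for formulas. For $\beta=2$ it is the determinant of the sine kernel,
\[
 \mathbb S_2^k(t)=\det\Big[\frac{\sin\pi(t_i-t_j)}{\pi(t_i-t_j)}\Big]_{1\le i,j\le k}.
\]
By \emph{bulk universality} we mean that for all $k$, locally uniformly in $t\in\R^k$,
\begin{equation}\label{univ}
 \lim_{N\to\infty}\frac1{\mu(a)^k}\,
 \rho_N^k\Big(a+\frac{t_1}{N\mu(a)},\dots,a+\frac{t_k}{N\mu(a)}\Big)=\Sb^k(t).
\end{equation}

For $\beta=2$, \eqref{univ} holds under local assumptions on $Q$ and $\mu$
\cite{PS,LL}. For other $\beta$, integrated forms of \eqref{univ} were established
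in \cite{BEY,BEY2,Sh,BFG,LSY}, for sufficiently smooth $Q$ and under global conditions
on $\mu$. Recently $\Sine$ has been characterized intrinsically. Bourgade and Huang
\cite{BH} showed that for rational $\beta$ it is determined by its loop equations.
Assiotis \cite{A} and Chabredier and Lebl\'e \cite{CL} showed that for every $\beta$
it is the only solution, within suitable classes, of the Dobrushin--Lanford--Ruelle
(DLR) equations of \cite{DHLM}.

The systems introduced in \cite{GV} have the density
\begin{equation}\label{model}
 P_N(x):=\frac1{Z_N}\prod_{i<j}\varphi(x_i-x_j)\,e^{-N\sum_jQ(x_j)},
 \qquad \varphi(t):=|t|^\beta e^{-h(t)},
\end{equation}
where $Q$ is continuous and $h$ is continuous and even. From now on $\rho_N^k$ refers
to \eqref{model}. The conjecture of \cite{GV} is that \eqref{univ} remains true, under
smoothness and growth conditions which are left unspecified. It was proved there for
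$\beta=2$, when $h$ is a real analytic Schwartz function and $Q$ is even and real
analytic, with $\inf Q''$ larger than a constant depending on $h$. Under the same
conditions Venker \cite{V} treated all $\beta>0$, after integration against a test
function and averaging in $a$. Spacings and edge statistics of this class were studied
in \cite{SV,KV}. For general analytic mean-field interactions, the partition function
and global correlations were expanded in \cite{BGK}, assuming a unique and
nondegenerate minimizer of the energy. Small smooth mean-field perturbations of
$\beta$-ensembles were treated by transport maps in \cite{FG}.

We shall use the following assumptions, in which $\alpha\in(0,1)$ is arbitrary.
\begin{itemize}
\item[(G)] $\liminf_{|x|\to\infty}Q(x)/\log|x|>0$, and there are $\theta\in(0,1)$ and
$C>0$ such that for $|x-y|\ge1$
\[
 -C\big(1+|Q(x)|+|Q(y)|\big)\le\log\varphi(x-y)\le\theta\big(Q(x)+Q(y)\big)+C .
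\]
\item[(H)] $h$ is differentiable away from $0$, and the function $g(t):=th'(t)$,
$g(0):=0$, is locally $\alpha$-H\"older continuous on $\R$.
\item[(Q)] $U\subset\R$ is an open set on which $Q'$ exists and is locally
$\alpha$-H\"older continuous.
\end{itemize}
If $h$ is bounded, (G) follows from the usual condition
$\liminf Q(x)/\log|x|>\beta$. Condition (H) says that
\[
 b(t):=t\varphi'(t)/\varphi(t)=\beta-g(t)
\]
is locally H\"older continuous with $b(0)=\beta$. It holds for every even
$h\in C^{1,\alpha}_{\rm loc}$. It also allows cusps at the origin, such as
$h(t)=|t|^s$ with any $s>0$, or $\varphi(t)=(1-e^{-|t|})^\beta$.

Let $\nu_N:=N^{-1}\sum_j\delta_{x_j}$, and let $\M$ be the set of probability measures
which minimize the energy
\[
 I(\nu):=\frac12\iint W(x,y)\,d\nu(x)\,d\nu(y),\qquad
 W(x,y):=Q(x)+Q(y)-\log\varphi(x-y).
\]
Probability measures carry the weak topology. Our first result concerns the global scale.

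\begin{thrm}\label{global}
Let $\beta>0$ and assume {\rm(G)}.

{\rm(a)} The set $\M$ is nonempty and compact, its elements are supported in a common
compact set, and the distance from $\nu_N$ to $\M$ tends to $0$ in probability. Every
subsequence has a further subsequence along which the law of $\nu_N$ converges to a
probability measure $\Pi$ on $\M$, and then
$\rho_N^k\to\int\mu^{\otimes k}\,d\Pi(\mu)$ weakly for all $k$.

{\rm(b)} If {\rm(H)} and {\rm(Q)} hold, then every $\mu\in\M$ has a density on $U$,
and $(\mu,a)\mapsto\mu(a)$ is continuous on $\M\times U$.
\end{thrm}

\begin{remark*}
(a) Part (a) is a standard large deviation result; compare \cite{CGZ,BGK}.

(b) The minimizer is unique if $h$ is positive semi-definite, because $I$ is then
strictly convex. It is also unique if $\inf Q''>\max\{0,\sup(-h'')\}$, because $I$ is
then strictly convex along linear interpolations of quantile functions.
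\end{remark*}

Our main result identifies the local limit.

\begin{thrm}\label{local}
Let $\beta>0$ and assume {\rm(G)}, {\rm(H)} and {\rm(Q)}. Let $N\to\infty$ along a
sequence for which the law of $\nu_N$ converges to $\Pi$. Then for $k=1,2,\dots$,
\begin{equation}\label{main}
 \rho_N^k\Big(a+\frac{t_1}N,\dots,a+\frac{t_k}N\Big)\longrightarrow
 \int_\M\mu(a)^k\,\Sb^k\big(\mu(a)t_1,\dots,\mu(a)t_k\big)\,d\Pi(\mu),
\end{equation}
uniformly for $t$ in compact subsets of $\R^k$ and $a$ in compact subsets of $U$.

In particular, if $I$ has a unique minimizer $\mu$, then \eqref{univ} holds along the
full sequence, uniformly for $a$ in compact subsets of $\{a\in U:\mu(a)>0\}$.
\end{thrm}

\begin{remark*}
(a) We assume no convexity, analyticity, symmetry or smallness, and nothing about the
support of the minimizers, their edges or their nondegeneracy. Outside $U$ the field
is merely continuous.

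(b) By the previous remark, the theorem contains the bulk results of \cite{GV,V}, with
the threshold $\inf Q''>\sup(-h'')$ for all their $h$. For general $\beta$ it appears
to be new even when $h=0$, both in its hypotheses and in the mode of convergence. For
$h=0$ and $\beta=2$, Levin and Lubinsky \cite{LL} need slightly less than (Q), namely
continuity of $Q'$ and of the density.

(c) The mixture in \eqref{main} cannot be avoided. For every $\beta$ it is nontrivial
already for some polynomials $h$ and $Q$; see Section~\ref{sec:ex}. We do not
determine $\Pi$ when there are several minimizers.
\end{remark*}

It is natural to hope that (H) can be dropped, so that only the order of the zero of
$\varphi$ matters. This is false. On the H\"older scale, $h\in C^{1+\e}$ is enough by
the theorems above, whereas $h\in C^{1-\e}$ is not.

\begin{thrm}\label{counter}
{\rm(a)} There is a bounded even $h$, H\"older continuous of every order less than
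one, such that for all $\beta>0$ and all $Q$ satisfying {\rm(G)}, no minimizer of $I$
dominates a positive multiple of Lebesgue measure on any interval. Thus
Theorem~{\rm\ref{global}(b)} fails for every smooth $Q$.

{\rm(b)} For every $\beta>2$ there are a compactly supported even $h$, H\"older
continuous of every order less than one, and $Q\in C^\infty(\R)$ satisfying {\rm(G)},
with the following properties. The minimizer $\mu$ is unique, and it has a $C^\infty$
density which equals $1$ on $[-\frac14,\frac14]$. Nevertheless, for $k=1$ or for $k=2$,
\eqref{univ} does not hold uniformly in $a\in[-\frac14,\frac14]$.
\end{thrm}

We do not know whether an example as in (b) exists for $\beta\le2$, and we leave open
the borderline case of Lipschitz functions $h$.

The proofs in \cite{GV,V} compare $P_N$ with the $\beta$-ensemble in the field
$Q+h*\mu$, and convexity is needed to control the ratio of the two densities. We make
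no global comparison. Instead we show that the Stieltjes transform of $\nu_N$ satisfies
an approximate quadratic equation near $a$. Small scales contribute little to its
coefficients, and large scales contribute continuous functions of $\nu_N$. We keep
these functions as \emph{random} coefficients, so that no stability on the global
scale is needed. The moment method which turns this equation into a local law is due
to Bourgade, Mody and Pain \cite{BMP}. We then identify the local limit through the
DLR equations, stationarity and uniqueness, which is the scheme carried out for
$\beta$-ensembles in \cite{CL}. Finally, Markov's inequality for polynomials upgrades
convergence in law to uniform convergence of the correlation functions.

The paper is organized as follows. Section~\ref{sec:ex} contains the examples and the
proof of Theorem~\ref{counter}. In Section~\ref{sec:trunc} we reduce to a compact
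interval. The quadratic equation is derived in Section~\ref{sec:quad} and the local
law in Section~\ref{sec:mom}. Section~\ref{sec:corr} gives equicontinuity of the
correlation functions, and Theorems~\ref{global} and~\ref{local} are proved in
Section~\ref{sec:proof}. The Appendix contains a short proof of the uniqueness theorem
that we use. Throughout, $C$ and $c$ denote positive constants independent of $N$,
$\E$ is expectation, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable.

\section{Examples}\label{sec:ex}

Nothing in this section is used later. We first exhibit a genuine mixture. Let
$h(t)=\gamma t^2$ and $Q(x)=x^4-\gamma x^2$. Then
\[
 I(\nu)=I_0(\nu)-\gamma\Big(\int x\,d\nu\Big)^2,
\]
where $I_0$ is the energy for $h=0$ and the field $x^4$. For large $\gamma$ we have
$\min I<\min I_0$, so every minimizer has nonzero mean. Since $P_N$ is invariant under
reflection, so is every limit $\Pi$, and $\Pi$ is not a point mass. By
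Theorem~\ref{global}(b) there is a point $a$ at which $\mu(a)$ is not $\Pi$-a.s.\
constant. At this point the limit in \eqref{main} is a nontrivial mixture.

We write $\hat f(\omega):=\int e^{-i\omega t}f(t)\,dt$. Recall that a compactly
supported signed measure $\nu$ of total mass zero and finite logarithmic energy satisfies
\begin{equation}\label{logenergy}
 \iint\log|x-y|^{-1}\,d\nu(x)\,d\nu(y)=\frac1{2\pi}\int\frac\pi{|\omega|}\,|\hat\nu(\omega)|^2\,d\omega .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{counter}{\rm(a)}]
Let $h(t):=-\sum_{n\ge1}n2^{-n}\cos(2^nt)$, which is H\"older continuous of every order
less than one. Suppose that $\mu\in\M$ dominates a multiple of Lebesgue measure on an
open interval $J$. Take $0\le\chi\in C_c^\infty(J)$, $\chi\not\equiv0$, and let $\nu$
have the density $\lambda^{-1}(\chi(x)\sin\lambda x)'$ with $\lambda=2^n$. As
$n\to\infty$, \eqref{logenergy} is $O(1/\lambda)$, while
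\[
 \iint h(x-y)\,d\nu\,d\nu\le-n\lambda^{-1}|\hat\nu(\lambda)|^2\le-cn/\lambda .
\]
For large $n$ and small $\e$, the measures $\mu\pm\e\nu$ are therefore probability
measures with $I(\mu+\e\nu)+I(\mu-\e\nu)<2I(\mu)$, a contradiction.
\end{proof}

For part (b) we construct an interaction which is stable for continuous densities, but
unstable for particles. That this should be possible for $\beta>2$ is suggested by the
expansion of the structure function of $\Sine$ in \cite{FJM}. We detect the instability
by the following inequality of Bogoliubov type.

\begin{lemma}\label{bog}
Let $h,Q\in C^2(\R)$ satisfy {\rm(G)}, with $h''$ bounded. For real
$v\in C_c^\infty(\R)$ and $v_j:=v(x_j)$,
\begin{equation}\label{hess}
 \E\bigg[\sum_jv'(x_j)^2+N\sum_jQ''(x_j)v_j^2+
 \sum_{i<j}\Big(\frac\beta{(x_i-x_j)^2}+h''(x_i-x_j)\Big)(v_i-v_j)^2\bigg]\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
For small $\e$, $p_\e(x):=P_N(x_1+\e v_1,\dots,x_N+\e v_N)\prod_j(1+\e v'(x_j))$ is a
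probability density. By Jensen's inequality, $\E\log(p_\e p_{-\e}/p_0^2)\le0$. Divide by
$\e^2$ and let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}{\rm(b)}]
\emph{Choice of constants.} Let $\xi$ be $\Sine$ and $r(t):=\Sb^2(0,t)$. Let $\Sigma$ be
the spectral measure of the covariance measure $\delta_0+(r(t)-1)\,dt$, normalized by
$\operatorname{Var}\int f\,d\xi=\int|\hat f|^2\,d\Sigma$; see \cite[Chapter~8]{DVJ}. We
have $\operatorname{Var}\xi((0,\ell])=O(\log^2\ell)$, by \eqref{discrepancy} below or by
\cite{NV}. Taking $\ell=1/\kappa$ gives $\Sigma([-\kappa,\kappa])=o(\kappa)$ as
$\kappa\to0$. The function
\[
 F(t):=\Big(\frac{2\sin(\kappa t/2)}{\kappa t}\Big)^2\quad\text{has}\quad
 \hat F(\omega)=\frac{2\pi}\kappa\Big(1-\frac{|\omega|}\kappa\Big)_+ .
\]
Hence $1+\int(r-1)F\,dt=\int\hat F\,d\Sigma=o(1)$, that is,
$\int rF\,dt=2\pi/\kappa-1+o(1)$. Since $\beta>2$, we can fix a small $\kappa>0$ with
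$\Sigma(\{\kappa\})=0$, and then $\vartheta\in(0,1)$, such that
\begin{equation}\label{choice}
 \frac12+\frac\beta4\int rF\,dt<\vartheta^2\,\frac{\pi\beta}{2\kappa}.
\end{equation}
Fix a real $\chi\in C_c^\infty((-\frac18,\frac18))$ with $\int\chi^2=1$. Fix an even
$\psi\in C_c^\infty((-\frac1{16},\frac1{16}))$ with $\psi\ge0$, $\hat\psi\ge0$ and
$\int\psi=1$, so concentrated that
$\iint\psi(x-y)\chi(x)\chi(y)\,dx\,dy\ge\vartheta$.

\emph{The model.} For a rapidly increasing sequence of integers $N_n$, put
$\lambda_n:=\kappa N_n$ and
\[
 h:=\sum_nh_n,\qquad h_n(t):=-\frac{2\pi\beta\vartheta}{\lambda_n}\,\psi(t)\cos(\lambda_nt).
\]
The $s$-H\"older norm of $h_n$ is $O(\lambda_n^{s-1})$, so $h$ is H\"older continuous of
every order $s<1$. We have
$\hat h_n(\omega)=-\pi\beta\vartheta\lambda_n^{-1}
(\hat\psi(\omega-\lambda_n)+\hat\psi(\omega+\lambda_n))$, where $\hat\psi$ is a Schwartz
function with $0\le\hat\psi\le1$. If the $N_n$ are large and sparse enough, then
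\begin{equation}\label{sparse}
 \sup_\omega|\omega\hat h(\omega)|<\pi\beta,\qquad
 \sum_{m<n}\lambda_m=o(N_n),\qquad N_n^2\sum_{m>n}\lambda_m^{-1}=o(1).
\end{equation}
Let $\mu\in C_c^\infty(\R)$ be a probability density equal to $1$ on
$[-\frac14,\frac14]$. Let $\zeta\ge0$ be smooth, zero on the support of $\mu$, and equal
to $x^2$ for large $|x|$. Then $Q:=(\log\varphi)*\mu+\zeta$ is smooth and satisfies (G).
For compactly supported $\nu$ of finite energy, \eqref{logenergy} gives
\[
 I(\nu)-I(\mu)=\int\zeta\,d\nu+\frac1{4\pi}\int
 \Big(\frac{\pi\beta}{|\omega|}+\hat h(\omega)\Big)|\hat\nu(\omega)-\hat\mu(\omega)|^2\,d\omega .
\]
By \eqref{sparse} and Theorem~\ref{global}(a), $\mu$ is the unique minimizer.

\emph{The contradiction.} Suppose that \eqref{univ} holds for $k=1,2$, uniformly in
$a\in[-\frac14,\frac14]$. Let $N=N_n$ and $\lambda=\lambda_n$. By \eqref{sparse},
deleting the $h_m$ with $m>n$ multiplies $P_N$ by $1+o(1)$, uniformly. We do so, and
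apply Lemma~\ref{bog} with $v(x):=\lambda^{-1}\chi(x)\sin\lambda x$. We divide
\eqref{hess} by $N$ and compute the limit of each term.

The first term tends to $\frac12$. Since $v=O(1/N)$, the terms containing $Q''$ and
$h_m''$, $m<n$, tend to $0$, again by \eqref{sparse}. For bounded $t$,
\[
 \Big(\frac{v(x+t/N)-v(x)}{t/N}\Big)^2=\chi(x)^2\cos^2(\lambda x+\kappa t/2)\,F(t)+o(1).
\]
Thus the pairs with $N|x_i-x_j|\le T$ contribute $\frac\beta4\int_{-T}^TrF\,dt+o(1)$ to
the term containing $\beta$. The other pairs contribute $O(1/T)+o(1)$. Indeed, the
numbers of particles in subintervals of $[-\frac14,\frac14]$ of length $1/N$ have bounded
second moments, and the pairs with a particle outside $[-\frac14,\frac14]$ contribute
$O(1/N)$. So this term tends to $\frac\beta4\int rF\,dt$.

Finally, $h_n''=2\pi\beta\vartheta\lambda\Psi+O(1)$ with $\Psi(t):=\psi(t)\cos\lambda t$.
Up to $o(1)$, the last term is therefore
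\begin{equation}\label{lastterm}
 2\pi\beta\vartheta\kappa\Big(\E\sum_{i,j}\Psi(x_i-x_j)v_i^2-\E\sum_{i,j}\Psi(x_i-x_j)v_iv_j\Big).
\end{equation}
The first sum is at most $CN^{-1}\sup_{|x|\le1/8}|Z(x)|$ in modulus, where
$Z(x):=\sum_j\psi(x-x_j)e^{i\lambda x_j}$. Cover $[-\frac3{16},\frac3{16}]$ by $O(N/\ell)$
disjoint intervals $J$ of length $\ell/N$. Then
\[
 \sup_{|x|\le1/8}|Z(x)|\le C\ell+C\sum_J\Big|\sum_{x_j\in J}e^{i\lambda x_j}\Big| .
\]
Uniformly in $J$, the second moment of the inner sum tends to
$\E|\int_0^\ell e^{i\kappa t}\,d\xi(t)|^2$. This is $o(\ell^2)$ as $\ell\to\infty$,
because $\Sigma(\{\kappa\})=0$. Hence the first expectation in \eqref{lastterm} tends
to $0$. Since $\Psi$ is positive semi-definite, Jensen's inequality bounds the second
expectation from below by
\[
 N^2\iint\Psi(x-y)v(x)v(y)\rho_N^1(x)\rho_N^1(y)\,dx\,dy\longrightarrow
 \frac1{4\kappa^2}\iint\psi(x-y)\chi(x)\chi(y)\,dx\,dy\ge\frac\vartheta{4\kappa^2}.
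\]
So the upper limit of \eqref{lastterm} is at most $-\vartheta^2\pi\beta/(2\kappa)$.
Adding the terms, we see that \eqref{hess} contradicts \eqref{choice}.
\end{proof}

\section{Truncation and global asymptotics}\label{sec:trunc}

The arguments in this section are standard; compare \cite{J} and \cite[Section~5]{GV}.
They use only (G). After adding a constant we may assume $Q\ge1$. Then for all $x,y$,
\begin{equation}\label{lowerW}
 W(x,y)\ge(1-\theta)\big(Q(x)+Q(y)\big)-C,\qquad
 \int_0^1\log\varphi(t-x)\,dt\ge-CQ(x).
\end{equation}

\begin{lemma}\label{trunc}
Fix $k$. If $L$ and $N$ are large enough, then $P_N([-L,L]^N)\ge1-e^{-N}$, and
\[
 \int_{\R^{N-k}\setminus[-L,L]^{N-k}}P_N(t,x)\,dx\le e^{-N}\qquad\text{for all }t\in\R^k .
\]
\end{lemma}

\begin{proof}
Fix $l\ge1$. For $N-l\le n\le N$ let $Z^{(n)}$ and $\E^{(n)}$ be the normalizing
constant and the expectation for $n$ particles in the field $NQ$, and put
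$S:=\sum_{j\le n}Q(x_j)$. By \eqref{lowerW} the unnormalized density is at most
$e^{CN^2-(1-\theta)NS}$. Jensen's inequality on $[0,1]^n$ gives
$Z^{(n)}\ge e^{-CN^2}$. Hence $\E^{(n)}e^{(1-\theta)NS/2}\le e^{CN^2}$, and by Jensen's
inequality $\E^{(n)}S\le CN$ and $\E^{(n)}e^{lS}\le e^{CN}$. Once more by Jensen's
inequality and \eqref{lowerW},
\[
 \frac{Z^{(n+1)}}{Z^{(n)}}\ge\E^{(n)}\int_0^1e^{-NQ(t)}\prod_j\varphi(t-x_j)\,dt\ge e^{-CN}.
\]
It follows that
\[
 \rho_N^l(t)=\frac{Z^{(N-l)}}{Z^{(N)}}\,e^{-N\sum_iQ(t_i)}\prod_{i<j}\varphi(t_i-t_j)\;
 \E^{(N-l)}\prod_{i,j}\varphi(t_i-x_j)\le e^{CN-(1-\theta)N\sum_iQ(t_i)} .
\]
Take $l=1$ and $l=k+1$, integrate the last variable over $|t_l|>L$, and multiply by $N$.
\end{proof}

\begin{lemma}\label{ldp}
The set $\M$ is nonempty and compact, and its elements are supported in a common
compact set. The distance from $\nu_N$ to $\M$ tends to $0$ in probability.
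\end{lemma}

\begin{proof}
By \eqref{lowerW}, $I$ is lower semicontinuous with compact level sets, so $\M$ is
nonempty and compact. Let $\mu\in\M$. Comparing $\mu$ with $(1+\e f)\mu$ for bounded $f$
of mean zero, we get $\int W(x,y)\,d\mu(y)=2\min I$ for $\mu$-a.e.\ $x$. By
\eqref{lowerW}, $Q$ is bounded on the support of $\mu$, uniformly in $\mu$.

Choose $L$ as in Lemma~\ref{trunc} and such that these supports lie in $(-L,L)$. The
unnormalized density is $\exp\{-\sum_{i<j}W(x_i,x_j)-\sum_jQ(x_j)\}$. If $\nu$ has a
bounded density and compact support, Jensen's inequality gives
$Z_N\ge e^{-N^2I(\nu)-O(N)}$. Mollifying a minimizer does not increase its logarithmic
energy, so $Z_N\ge e^{-N^2(\min I+o(1))}$. Let $I^A$ be the energy with kernel
$\min\{W,A\}$. Then $\sum_{i<j}W(x_i,x_j)\ge N^2I^A(\nu_N)-AN/2$. If $\mathcal F$ is a
closed set of probability measures on $[-L,L]$ which is disjoint from $\M$, then by
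compactness $\inf_{\mathcal F}I^A>\min I$ for large $A$. Hence
$P_N(\nu_N\in\mathcal F)\le e^{-cN^2}$ for large $N$.
\end{proof}

\section{The associated quadratic equation}\label{sec:quad}

From now on we assume (G), (H) and (Q). Fix $k$ and a compact set $K\subset U$. Take $L$
so large that Lemma~\ref{trunc} applies and that $(-L,L)$ contains $K$ and the supports
of all minimizers. \emph{We replace $P_N$ by its normalized restriction to $[-L,L]^N$},
keeping the notation. By Lemma~\ref{trunc} this affects neither side of \eqref{main} in
the limit. Let $\cP$ be the compact space of probability measures on $[-L,L]$.

Choose $\eta_0\in(0,1)$ such that the closed $3\eta_0$-neighborhood of $K$ lies in
$U\cap(-L,L)$. Choose a real $\chi\in C_c^\infty((-2\eta_0,2\eta_0))$ equal to $1$ on
$[-\eta_0,\eta_0]$, and put $\sigma:=\alpha/4$. For $\nu\in\cP$, $a\in K$ and
$0<|\eta|\le\eta_0$ define
\begin{gather*}
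 u(x):=\frac1{x-a-i\eta},\qquad v(x):=\chi(x-a)u(x),\\
 m:=\int u\,d\nu,\qquad Y:=1+\int|x-a|^\sigma|u(x)|\,d\nu(x),\\
 \Lambda:=\frac12\iint\frac{v(x)-v(y)}{x-y}\,b(x-y)\,d\nu(x)\,d\nu(y)-\int vQ'\,d\nu ,
\end{gather*}
where the difference quotient is $v'(x)$ on the diagonal. The quantity $-\Lambda$ is the
first variation of the energy along the vector field $v$. We define $B$ and $D$ by
\begin{equation}\label{quad}
 B:=\frac1\beta\Big(Q'(a)-\int g(x-a)u(x)\,d\nu(x)\Big),\qquad
 \Lambda=-\frac\beta2\big((m+B)^2+D\big).
\end{equation}
For fixed $\eta$, all these quantities are continuous in $(\nu,a)\in\cP\times K$. We
display only the arguments that matter. The next lemma says that $B$ and $D$ hardly
depend on small scales.

\begin{lemma}\label{coeff}
Uniformly in $\nu\in\cP$, $a\in K$ and $0<|\eta|\le\delta\le\eta_0$,
\begin{gather}
 |B(\eta)|\le CY(\eta),\qquad|D(\eta)|\le CY(\eta)^2,\label{size}\\
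 |B(\eta)-B(\delta)|\le C\delta^\sigma Y(\eta),\qquad
 |D(\eta)-D(\delta)|\le C\delta^\sigma Y(\eta)^2.\label{slow}
\end{gather}
Moreover, for all $\eta,\delta\in(0,\eta_0]$,
\begin{equation}\label{dyadic}
 Y(\eta)\le\frac C\delta+C\sum_{j\ge0:\,2^j\eta\le\delta}(2^j\eta)^\sigma|m(2^j\eta)| .
\end{equation}
\end{lemma}

\begin{proof}
Translate so that $a=0$. Put
\[
 q:=\chi Q'-Q'(0),\qquad\tilde u:=(\chi-1)u,\qquad g_2(x,y):=g(x-y)-g(x)-g(y).
\]
Since $g$ is even and $g(0)=0$, we have $|g_2(x,y)|\le C\min\{|x|,|y|\}^\alpha$. Thus on
the bounded range in question,
\begin{equation}\label{holder}
 |g(x)|+|q(x)|\le C|x|^{2\sigma},\qquad|g_2(x,y)|\le C|x|^{2\sigma}|y|^{2\sigma}.
\end{equation}
Insert $v=u+\tilde u$ and $(u(x)-u(y))/(x-y)=-u(x)u(y)$ into $\Lambda$, and use
$b(x-y)=\beta-g(x)-g(y)-g_2(x,y)$ in the part coming from $u$. This gives
\begin{align*}
 D=-B^2+\frac1\beta\bigg(2\int qu\,d\nu&-\iint g_2(x,y)u(x)u(y)\,d\nu\,d\nu\\
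 &-\iint\frac{\tilde u(x)-\tilde u(y)}{x-y}\,b(x-y)\,d\nu\,d\nu\bigg).
\end{align*}
As $\tilde u$ vanishes on $[-\eta_0,\eta_0]$, the last integral is bounded and Lipschitz
in $\eta\in[-\eta_0,\eta_0]$. Now \eqref{size} follows from \eqref{holder}. So does
\eqref{slow}, because $Y(\delta)\le Y(\eta)$ and
\[
 |u_\eta(x)-u_\delta(x)|\le2\delta|u_\delta(x)||u_\eta(x)|\le2(\delta/|x|)^\sigma|u_\eta(x)| .
\]
For \eqref{dyadic} we may assume $\eta\le\delta$. Split the integral in $Y$ into
$|x|\le\eta$, the shells $2^{j-1}\eta<|x|\le2^j\eta\le\delta$, and a remainder on which
$|x|>\delta/2$. Then use $\nu([-\ell,\ell])\le2\ell\Im m(\ell)$.
\end{proof}

\begin{prop}\label{density}
There are real continuous functions $B_*,D_*$ on $\M\times K$ such that
\[
 |B(\mu,a,\eta)-B_*(\mu,a)|+|D(\mu,a,\eta)-D_*(\mu,a)|\le C\eta^\sigma
\]
for $\mu\in\M$, $a\in K$ and $0<\eta\le\eta_0$. In the interior of $K$, every $\mu\in\M$
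has the density
\begin{equation}\label{dens}
 \mu(a)=\pi^{-1}\sqrt{\max\{D_*(\mu,a),0\}}.
\end{equation}
\end{prop}

\begin{proof}
A minimizer has no atoms. Pushing it forward under $x\mapsto x+\e\Re v(x)$ and
$x\mapsto x+\e\Im v(x)$, and differentiating the energy at $\e=0$, we get $\Lambda=0$.
Hence $|m(\eta)|\le CY(\eta)$ by \eqref{quad} and \eqref{size}. By \eqref{dyadic}, the
finite number $A(\eta):=\sup_{\eta\le\eta'\le\eta_0}|m(\eta')|$ satisfies
$A(\eta)\le C/\delta+C\delta^\sigma A(\eta)$. Choosing $\delta$ small, we see that $m$,
and then $Y$, are uniformly bounded. By \eqref{slow}, $B(\eta)$ and $D(\eta)$ converge
uniformly as $\eta\to0$ from either side, at the stated rate. The limits are
continuous. They are real, since changing the sign of $\eta$ conjugates $B$ and $D$.

Thus $(m+B)^2\to-D_*$ and $\Im B\to0$ uniformly. Since $\Im m>0$ for $\eta>0$, and
$2(\Im w)^2=|w^2|-\Re(w^2)$, the Poisson integral $\pi^{-1}\Im m$ of $\mu$ converges
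uniformly to the right-hand side of \eqref{dens}.
\end{proof}

\section{Moment inequalities}\label{sec:mom}

In this section $m,Y,\Lambda,B,D$ are evaluated at $\nu=\nu_N$, and
$1/N\le\eta\le\eta_0$. For a smooth function $G$ of the particles write
$\partial_vG:=\sum_jv(x_j)\partial_{x_j}G$. The loop equation reads
\begin{equation}\label{loop}
 \E\Big[G\Big(\Lambda+\frac{2-\beta}{2N}\int v'\,d\nu_N\Big)+\frac1{N^2}\partial_vG\Big]=0 .
\end{equation}
For real $v$ it follows by substituting $x_j\mapsto x_j+\e v(x_j)$ in $\E G$ and
differentiating at $\e=0$. This is legitimate for all $\beta>0$, since $b$ and the
difference quotients of $v$ are bounded. Complex $v$ follow by linearity. From
$\int|u|^2\,d\nu_N=\Im m/\eta$ and $|u|\le1/\eta$ we obtain
\begin{equation}\label{errors}
 \frac1N\int|v'|\,d\nu_N\le\frac{C(1+|m|)}{N\eta},\qquad
 \frac{|\partial_vm|+|\partial_v\overline m|}{N^2}\le\frac{C|m|}{(N\eta)^2}.
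\end{equation}

\begin{prop}\label{apriori}
For every $p\ge1$ we have $\|m\|_p+\|Y\|_p\le C_p$, uniformly in $N$, $a\in K$ and
$1/N\le\eta\le\eta_0$.
\end{prop}

\begin{proof}
Let $p\ge2$ be an integer, and take $G=m^{p-2}\overline m^{\,p}$ in \eqref{loop}. By
\eqref{quad}, \eqref{size}, \eqref{errors} and $Y\ge1$,
\[
 \E|m|^{2p}\le C_p\,\E\big[|m|^{2p-1}Y+|m|^{2p-2}Y^2\big].
\]
H\"older's inequality gives $\|m\|_{2p}\le C_p\|Y\|_{2p}$. By \eqref{dyadic}, the finite
number $A:=\sup_{1/N\le\eta\le\eta_0}\|m(\eta)\|_{2p}$ satisfies
$A\le C_p/\delta+C_p\delta^\sigma A$. Choose $\delta$ small, depending on $p$, and then
use \eqref{dyadic} again.
\end{proof}

Let $a_N\to a$, where $a$ lies in the interior of $K$. We pass to the local scale by setting
\[
 y_j:=N(x_j-a_N),\qquad\xi_N:=\sum_j\delta_{y_j},\qquad m_N(z):=\sum_j\frac1{y_j-z}.
\]
Thus $m_N(z)$ is $m$ at the point $a_N+\Re z/N$ with $\eta=\Im z/N$. Since
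$\xi_N([y-\ell,y+\ell])\le2\ell\Im m_N(y+i\ell)$, Proposition~\ref{apriori} gives
\begin{equation}\label{count}
 \|\xi_N([y-\ell,y+\ell])\|_p\le C_p\ell\qquad\text{if }\ell\ge1\text{ and }a_N+y/N\in K
\end{equation}
(for $\ell>N\eta_0$ this is trivial). Extend $B_*(\cdot,a)$ and $D_*(\cdot,a)$ from $\M$
to real continuous functions $B_*,D_*$ on $\cP$. The following is our local law.

\begin{prop}\label{locallaw}
Let $p\ge1$ and $\Im z\ge1$, and evaluate $B,D$ at the point $a_N+\Re z/N$ with
$\eta=\Im z/N$. Then
\begin{gather}
 \|B-B_*(\nu_N)\|_p+\|D-D_*(\nu_N)\|_p\to0,\label{BD}\\
 \limsup_{N\to\infty}\big\|(m_N(z)+B_*(\nu_N))^2+D_*(\nu_N)\big\|_p\le\frac{C_p}{\Im z},\label{ll}
\end{gather}
where $C_p$ does not depend on $z$.
\end{prop}

\begin{proof}
Fix $\delta\in(0,\eta_0]$. By \eqref{slow} and Proposition~\ref{apriori},
$\|B-B(\delta)\|_p\le C_p\delta^\sigma$ for large $N$. The function $B(\delta)$ is
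continuous on $\cP\times K$, and on $\M\times\{a\}$ it is within $C\delta^\sigma$ of $B_*$.
Hence Lemma~\ref{ldp} gives $\limsup\|B(\delta)-B_*(\nu_N)\|_p\le C\delta^\sigma$. Let
$\delta\to0$. The same argument applies to $D$, and \eqref{BD} follows.

The coefficients $B,D$ need not be differentiable in the particles, so we smooth them.
Given $\e\in(0,1)$, the Stone--Weierstrass theorem provides real polynomials
$\tilde B,\tilde D$ in finitely many moments of $\nu$ which are within $\e$ of $B_*,D_*$
on $\cP$. Since $|v|\le CN$, we have
$|\partial_v\tilde B|+|\partial_v\tilde D|\le C_\e N$. Put
$\Phi:=(m+\tilde B)^2+\tilde D$, and let $p$ be an integer. By \eqref{quad}, \eqref{BD},
\eqref{errors} and Proposition~\ref{apriori},
\[
 \big\|\Lambda+\tfrac\beta2\Phi\big\|_{2p}\le C_p\e+o(1),\qquad
 N^{-2}\big\||\partial_v\Phi|+|\partial_v\overline\Phi|\big\|_p\le C_p(\Im z)^{-2}+o(1).
\]
Take $G=\Phi^{p-1}\overline\Phi^{\,p}$ in \eqref{loop}. By H\"older's inequality,
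$A:=\|\Phi\|_{2p}$ satisfies
\[
 A^{2p}\le C_pA^{2p-1}\big(\e+(\Im z)^{-1}+o(1)\big)+C_pA^{2p-2}\big((\Im z)^{-2}+o(1)\big).
\]
Therefore $\limsup A\le C_p(\e+1/\Im z)$. Letting $\e\to0$ proves \eqref{ll}.
\end{proof}

\section{Bounding the correlation functions}\label{sec:corr}

As a function of one particle, the density is locally a power of a polynomial times a
slowly varying factor. This turns the moment bounds into pointwise bounds.

\begin{lemma}\label{markov}
Let $J$ be a compact interval of length at least one, and let $\Gamma\ge1$. Let
$F=|P|^\beta e^f$, where $P$ is a polynomial of degree at most $\Gamma$ and
$|f(t)-f(t')|\le\Gamma|t-t'|^\alpha$ on $J$. Then, with $\kappa:=\min\{\alpha,\beta\}$,
\[
 |F(t)-F(t')|\le C\,\Gamma^{2+1/\alpha}|t-t'|^\kappa\sup_JF\qquad(t,t'\in J),
\]
where $C$ depends only on $\beta$.
\end{lemma}

\begin{proof}
The claim is trivial unless $t,t'$ lie in an interval $J'\subset J$ of length
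$\Gamma^{-1/\alpha}$. Let $S:=\sup_{J'}|P|$. Markov's inequality gives
$|P'|\le2\Gamma^{2+1/\alpha}S$ on $J'$, and so
\[
 \big||P(t)|^\beta-|P(t')|^\beta\big|\le CS^\beta\big(\Gamma^{2+1/\alpha}|t-t'|\big)^{\min\{\beta,1\}}.
\]
Also $|e^{f(t)}-e^{f(t')}|\le\Gamma|t-t'|^\alpha\sup_{J'}e^f$. The oscillation of $f$ on
$J'$ is at most one, so $S^\beta\sup_{J'}e^f\le e\sup_JF$. The claim follows.
\end{proof}

\begin{prop}\label{equi}
For every $R\ge1$, the functions $t\mapsto\rho_N^k(a_N+t_1/N,\dots,a_N+t_k/N)$ are
uniformly bounded and equicontinuous on $[-R,R]^k$ for large $N$.
\end{prop}

\begin{proof}
Let $J:=[-R,R]$. Write the density of the rescaled particles as $p(t,y)$, with
$t\in\R^k$ and $y=(y_j)_{j>k}$. The function in question is $N^k\int p(t,y)\,dy$. Fix
$y$ and $t_2,\dots,t_k\in J$. As a function of $t_1\in J$, $p$ is a constant times
$|P(t_1)|^\beta e^{f(t_1)}$, where the zeros of $P$ are the other particles in
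$[-2R,2R]$. Each of these particles contributes to $f$ a term with bounded
$\alpha$-H\"older seminorm, because $|h'(t)|\le C|t|^{\alpha-1}$. The external field
contributes a term with bounded derivative. A particle with $|y_j|>2R$ contributes a
term with derivative
\[
 \frac{b((t_1-y_j)/N)}{t_1-y_j}=-\frac\beta{y_j-i}
 +O\Big(\frac1{|y_j-i|^2}+\frac{|y_j/N|^\sigma}{|y_j-i|}\Big).
\]
As $\sum_j|y_j-i|^{-2}=\Im\sum_j(y_j-i)^{-1}$, Lemma~\ref{markov} applies with
\[
 \Gamma=\Gamma(y):=C\bigg(1+\Big|\sum_{j>k}\frac1{y_j-i}\Big|+\sum_{j>k}\frac{|y_j/N|^\sigma}{|y_j-i|}\bigg).
\]
Applying it in each variable, we get for $t,t'\in J^k$
\[
 |p(t,y)-p(t',y)|\le C\Gamma^{2+1/\alpha}|t-t'|^\kappa\sup_{J^k}p(\cdot,y).
\]
In particular $p(\cdot,y)$ exceeds half its maximum on a cube of side at least
$c\Gamma^{-(2+1/\alpha)/\kappa}$. Hence there is an exponent $d=d(k,\alpha,\beta)$ such
that for $t\ne t'$ in $J^k$
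\[
 p(t,y)+\frac{|p(t,y)-p(t',y)|}{|t-t'|^\kappa}\le C\,\Gamma(y)^d\int_{J^k}p(t'',y)\,dt''.
\]
Multiply by $N^k$ and integrate over $y$. We have $\Gamma\le C(|m|+Y)$, where $m$ and $Y$
are evaluated at the full configuration, the point $a_N$ and $\eta=1/N$. By symmetry in
the particles, the right-hand side becomes at most $C\,\E[\xi_N(J)^k(|m|+Y)^d]$. This is
bounded by Proposition~\ref{apriori} and \eqref{count}.
\end{proof}

\section{Proofs of Theorems \ref{global} and \ref{local}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Part (a) follows from Lemma~\ref{ldp}, the compactness of $\M$, and the identity
$\int f\rho_N^k\,dt=\E\int f\,d\nu_N^{\otimes k}+O(1/N)$ for bounded $f$. Part (b) is
Proposition~\ref{density}, since $K\subset U$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
The right-hand side of \eqref{main} will be seen to be continuous in $(a,t)$. It is
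therefore enough to consider points $a_N\to a$ with $a$ in the interior of $K$, and to
prove locally uniform convergence in $t$ along a subsequence of any given subsequence.

We give point configurations $\xi$ the topology of weak convergence of the finite
measures $(1+y^2)^{-1}\xi(dy)$. By \eqref{count}, $\E\int(1+y^2)^{-1}d\xi_N\le C$ and
$\E\int_{|y|>\ell}y^{-2}\,d\xi_N\le C/\ell$, so the $\xi_N$ are tight. By
Proposition~\ref{apriori}, so are the real numbers $c_N:=\Re m_N(i)+B_*(\nu_N)$. Passing
to a subsequence, we may assume that
\[
 (\nu_N,\xi_N,c_N)\to(\mu,\xi,c_\infty)\quad\text{in law},
\]
where $\mu$ has the law $\Pi$. Put $\varrho:=\mu(a)$, a bounded random variable, and
\[
 s(z):=c_\infty+\int\Big(\frac1{y-z}-\frac y{1+y^2}\Big)\,d\xi(y).
\]
The same continuous function of $(\xi_N,c_N)$ equals $m_N(z)+B_*(\nu_N)$. By \eqref{ll},
\eqref{count} and Fatou's lemma,
\begin{equation}\label{limitlaw}
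 \|s(z)^2+D_*(\mu)\|_p\le\frac{C_p}{\Im z}\quad(\Im z\ge1),\qquad
 \sup_{y\in\R}\|\xi([y,y+1])\|_p\le C_p .
\end{equation}
We shall show that, given $\mu$, the process $\xi$ is $\Sine$ rescaled to intensity
$\varrho$. Below, $F$ denotes a continuous function on $\cP$ and $G$ a bounded continuous
function of the restriction of a configuration to a bounded set.

\medskip\noindent\emph{Step 1: given $\mu$, the process $\xi$ is stationary.}
We use the method of Fr\"ohlich and Pfister \cite{FP}, which was applied to the log-gas
in \cite{AS,CL}. Fix $\tau\in\R$ and a smooth $\psi$ which equals $1$ on $(-\infty,1]$
and $0$ on $[2,\infty)$. With $\langle y\rangle:=(1+y^2)^{1/2}$ and a large parameter $M$, let
\[
 f(y):=\tau\psi\big(M^{-1}\log\langle y\rangle\big),\qquad T_\pm(y):=y\pm f(y).
\]
For large $M$ we have $|f'|\le\frac12$, and for large $N$ the maps $T_\pm$ are
diffeomorphisms of the rescaled interval $[-L,L]$. Put
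$\Delta_{ij}:=(f(y_i)-f(y_j))/(y_i-y_j)$ and $\Delta_{jj}:=f'(y_j)$. Since
$(\log x)/(x-1)\le Cx^{-3/4}$ for $x\ge1$, we have for $|y_i|\le|y_j|$
\[
 |\Delta_{ij}|\le CM^{-1}\langle y_i\rangle^{-1/4}\langle y_j\rangle^{-3/4}\,
 \mathbf 1\{\langle y_i\rangle\le e^{2M}\}.
\]
Also $|\Delta_{ij}|\le C_M\langle y_j\rangle^{-1}\mathbf 1\{\langle y_i\rangle\le e^{2M}\}$.
Summing over dyadic shells, and using \eqref{count} with $p=2$ and the Cauchy--Schwarz
inequality, we get
\begin{equation}\label{MW}
 \E\sum_{i,j}\Delta_{ij}^2\le\frac C{M^2}\sum_{0\le l\le CM}\ \sum_{l'\ge l}2^{(l-l')/2}\le\frac CM,
 \qquad\E\sum_{i,j}|\Delta_{ij}|\le C_M\log N .
\end{equation}
For $|w|\le|t|/2$ in a bounded range, (H) gives
\[
 \Big|\log\frac{\varphi(t+w)\varphi(t-w)}{\varphi(t)^2}\Big|
 =\Big|\int_0^w\Big(\frac{b(t+r)}{t+r}-\frac{b(t-r)}{t-r}\Big)dr\Big|
 \le C\frac{w^2}{t^2}+C|w|^\alpha\frac{|w|}{|t|}.
\]
Similarly $|Q(x+w)+Q(x-w)-2Q(x)|\le C|w|^{1+\alpha}$ near $a$. Let $p$ be the density of
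$(y_j)_j$, and let $p_\pm(y):=p(T_\pm y_1,\dots,T_\pm y_N)\prod_jT_\pm'(y_j)$, which is the
density of $(T_\pm^{-1}y_j)_j$. The two estimates, used with $w=O(1/N)$, show that
\[
 \Big|\log\frac{p_+p_-}{p^2}\Big|\le C\sum_{i,j}\Delta_{ij}^2
 +CN^{-\alpha}\Big(\sum_{i,j}|\Delta_{ij}|+\xi_N(\operatorname{supp}f)\Big).
\]
By Jensen's inequality and \eqref{MW}, $\int\sqrt{p_+p_-}\ge e^{-C/M-o(1)}$, and hence
$\int|p_+-p_-|\le CM^{-1/2}+o(1)$. The maps $T_\pm^{-1}$ move each $x_j$ by at most
$|\tau|/N$, and for large $M$ they act as the shifts by $\mp\tau$ on any given bounded
set. Letting $N\to\infty$ and then $M\to\infty$, we find that $\E[F(\mu)G(\xi)]$ takes the
same value when $\xi$ is shifted by $\tau$ as when it is shifted by $-\tau$. As $F$, $G$
and $\tau$ are arbitrary, the claim follows.

\medskip\noindent\emph{Step 2: the number of points.}
On $\{\varrho=0\}$ we have $D_*(\mu)\le0$ by \eqref{dens}, so that
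$(\Im s)^2\le|s^2+D_*(\mu)|$. By \eqref{limitlaw},
\[
 \E\big[\xi([-\ell,\ell]);\varrho=0\big]\le2\ell\,\E\big[\Im s(i\ell);\varrho=0\big]\le C\ell^{1/2}.
\]
By Step 1 the left-hand side is linear in $\ell$. Hence $\xi$ is empty on $\{\varrho=0\}$.

On $\{\varrho>0\}$ we have $D_*(\mu)=\pi^2\varrho^2$ and $|s+i\pi\varrho|\ge\pi\varrho$.
Therefore
\begin{equation}\label{sclose}
 \big\|\varrho\,(s(z)-i\pi\varrho)\big\|_p\le C_p/\Im z\qquad(\Im z\ge1).
\end{equation}
For $\ell\ge2$, apply Cauchy's theorem to the rectangle $[0,\ell]+i[1,\ell]$. This gives
\[
 \Big\|\varrho\int_0^\ell\big(s(y+i)-i\pi\varrho\big)\,dy\Big\|_p\le C_p\log\ell .
\]
Now $\pi^{-1}\int_0^\ell\Im s(y+i)\,dy$ is the integral of
$\pi^{-1}(\arctan y+\arctan(\ell-y))$ with respect to $\xi$. This function differs from the
indicator of $(0,\ell]$ by at most $C\min\{(1+d)^{-1},\ell(1+d)^{-2}\}$, where $d$ is the
distance from $y$ to $\{0,\ell\}$. By the second bound in \eqref{limitlaw} we conclude that
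\begin{equation}\label{discrepancy}
 \big\|\varrho\,\big(\xi((0,\ell])-\varrho\ell\big)\big\|_p\le C_p\log\ell ,
\end{equation}
and the same holds for $(-\ell,0]$. The Borel--Cantelli lemma with $p=4$, and
monotonicity in $\ell$, show that almost surely, as $\ell\to\infty$,
\begin{equation}\label{rigid}
 \xi((0,\ell])=\varrho\ell+O(\ell^{1/3}),\qquad\xi((-\ell,0])=\varrho\ell+O(\ell^{1/3}).
\end{equation}
Write $\pv$ for the limit of integrals over $[-R,R]$ as $R\to\infty$. By \eqref{rigid} and
integration by parts, $\pv\int y(y^2+\ell^2)^{-1}d\xi(y)$ exists and tends to $0$ as
$\ell\to\infty$. Since $\Re s(i\ell)\to0$ in probability on $\{\varrho>0\}$ by
\eqref{sclose}, we obtain
\begin{equation}\label{force}
 c_\infty=\pv\int\frac y{1+y^2}\,d\xi(y)\qquad\text{a.s.\ on }\{\varrho>0\}.
\end{equation}

\medskip\noindent\emph{Step 3: the DLR equations.}
Let $J:=(-R,R)$ with $R\ge1$. For a configuration $\xi$ and $c\in\R$, define
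$w=w_{\xi,c}$ on $J$ by $w(0)=0$ and
\[
 w'(t):=\beta\bigg(c-\int_J\frac y{1+y^2}\,d\xi(y)
 +\int_{J^c}\Big(\frac1{y-t}-\frac y{1+y^2}\Big)d\xi(y)\bigg).
\]
Let $\mathcal K(\xi,c)$ be the law of the configuration obtained by keeping $\xi$ outside
$J$ and resampling its $n=\xi(J)$ points in $J$ with density proportional to
\begin{equation}\label{DLR}
 \prod_{i<j}|t_i-t_j|^\beta\prod_ie^{-w(t_i)} .
\end{equation}
Under $P_N$, the conditional density of the particles in $J$, given the others, has the
same form, with an additional factor $\prod_{i<j}e^{-h((t_i-t_j)/N)}$ and with $w$
replaced by a function $w_N$ such that $w_N(0)=0$ and
\[
 w_N'(t)=Q'(a_N+t/N)+\sum_{y_j\notin J}\frac{\beta-g((y_j-t)/N)}{y_j-t}.
\]
On the other hand, $w_{\xi_N,c_N}'(t)=\beta B_*(\nu_N)+\beta\sum_{y_j\notin J}(y_j-t)^{-1}$,
and at the point $a_N$ with $\eta=1/N$ we have
$\beta B=Q'(a_N)-\sum_jg(y_j/N)/(y_j-i)$. For $t\in J$ and $|y_j|\ge2R$, (H) gives
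\[
 \Big|\frac{g((y_j-t)/N)}{y_j-t}-\frac{g(y_j/N)}{y_j-i}\Big|\le\frac{C_RN^{-\alpha}}{|y_j-i|}.
\]
For $|y_j|<2R$, each of the two fractions has $L^1(J)$ norm at most $C_RN^{-\alpha}$. Hence
\[
 \sup_J|w_N-w_{\xi_N,c_N}|\le C_R|B-B_*(\nu_N)|+C_RN^{-\alpha}\Big(1+\sum_j\frac1{|y_j-i|}\Big).
\]
This tends to $0$ in probability by \eqref{BD}, since the last sum has expectation
$O(\log N)$ by \eqref{count}. As $\xi_N(J)$ is tight and $h$ is continuous, the total
variation distance between the conditional law and $\mathcal K(\xi_N,c_N)$ tends to $0$
in probability. Resampling inside $J$ changes $F(\nu_N)$ by $o(1)$. Therefore
\[
 \E\big[F(\nu_N)G(\xi_N)\big]=\E\Big[F(\nu_N)\int G\,d\mathcal K(\xi_N,c_N)\Big]+o(1).
\]
The inner integral is continuous at every pair $(\xi,c)$ with $\xi(\{\pm R\})=0$, and by
Step 1 the limit has this property almost surely. Thus
\[
 \E\big[F(\mu)G(\xi)\big]=\E\Big[F(\mu)\int G\,d\mathcal K(\xi,c_\infty)\Big].
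\]
By \eqref{force}, on $\{\varrho>0\}$ the potential in $\mathcal K(\xi,c_\infty)$ is given by
\begin{equation}\label{pot}
 w'(t)=\beta\,\pv\int_{J^c}\frac{d\xi(y)}{y-t},
\end{equation}
which depends only on the points outside $J$. So for $\Pi$-a.e.\ $\mu$ with $\varrho>0$,
the conditional law of $\xi$ given $\mu$ has the conditional densities \eqref{DLR},
\eqref{pot}, for all integers $R$.

\medskip\noindent\emph{Step 4: conclusion.}
The densities \eqref{DLR}, \eqref{pot} keep their form under dilations. By Steps 1--3,
for $\Pi$-a.e.\ $\mu$ with $\varrho>0$, the conditional law of $\xi$ dilated by the factor
$\varrho$ satisfies the hypotheses of Theorem~\ref{unique}. It is therefore a law which
depends on $\beta$ alone. The case $h=0$, $Q(x)=x^2$, $a=0$ and the theorem of Valk\'o
and Vir\'ag identify this law as $\Sine$. For $\varrho=0$ the process is empty.

The $k$th factorial moment measure of $\xi_N$ has the density
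\[
 \frac{N!}{(N-k)!\,N^k}\,\rho_N^k\Big(a_N+\frac{t_1}N,\dots,a_N+\frac{t_k}N\Big).
\]
By \eqref{count}, these measures converge vaguely to the $k$th factorial moment measure
of $\xi$. By Proposition~\ref{equi} and the Arzel\`a--Ascoli theorem, the densities
converge locally uniformly to a continuous density of that measure. In the Gaussian
case this shows that $\Sb^k$ can be chosen continuous. In general the limiting measure
has the density $\E[\varrho^k\Sb^k(\varrho t)]$, which is the right-hand side of
\eqref{main}. It is continuous in $(a,t)$ by Theorem~\ref{global}(b). This completes
the proof.
\end{proof}

\appendix
\section{Uniqueness for the DLR equations}

The following is a variant of the uniqueness theorems in \cite{A,CL}. Those assume
finite renormalized energy or a bound on the number variance, whereas an almost sure
bound is more convenient after conditioning on $\mu$. As in \cite{EHL,A}, the mechanism
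is the convexity of the logarithmic interaction in the gaps. We exploit it through the
Pr\'ekopa--Leindler inequality, in the manner of \cite{BL}: if $f_0,f_1,f\ge0$ on $\R^n$
satisfy $f(\frac{x+y}2)^2\ge f_0(x)f_1(y)$ for all $x,y$, then
$(\int f)^2\ge\int f_0\int f_1$.

\begin{thrm}\label{unique}
For each $\beta>0$ there is at most one law of a stationary point process $\xi$ on $\R$
with the following properties.
\begin{itemize}
\item[(i)] Almost surely, \eqref{rigid} holds with $\varrho=1$.
\item[(ii)] For arbitrarily large $R$, given the points outside $J=(-R,R)$ and the
number of points in $J$, the points in $J$ have density proportional to \eqref{DLR},
with $w$ as in \eqref{pot}.
\end{itemize}
\end{thrm}

\begin{proof}
Let $P$ and $\widetilde P$ be two such laws. Both are simple by (ii), and have intensity
one by (i) and the ergodic theorem. Label the points $\dots<X_0\le0<X_1<\cdots$. Fix a
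bounded Lipschitz function $f$ on $\R^q$, and put
\[
 S_n:=\frac1n\sum_{i=1}^{n-q}f\big(\log(X_{i+1}-X_i),\dots,\log(X_{i+q}-X_{i+q-1})\big).
\]
Under the Palm measure the gaps form a stationary sequence. Its law determines the
process, and it is equivalent to the law of the gaps under the process itself
\cite[Chapter~13]{DVJ}. By Birkhoff's theorem, $S_n$ converges almost surely, and the
Palm expectation of the limit is that of each summand. It thus suffices to show that
the limit is the same constant under $P$ and $\widetilde P$.

Suppose not. Then, after exchanging $P$ and $\widetilde P$ if necessary, there are
$\lambda<\tilde\lambda$ and $\delta>0$ such that $P(S_n\le\lambda)\ge2\delta$ and
$\widetilde P(S_n\ge\tilde\lambda)\ge2\delta$ for all large $n$. Choose $C_0$ such that
the event
\[
 E:=\big\{|\xi((0,\ell])-\ell|+|\xi((-\ell,0])-\ell|\le C_0(1+\ell)^{1/3}\text{ for all }\ell\ge0\big\}
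\]
has probability at least $1-\delta$ under both laws. On $E$ we have $X_i=i+O(n^{1/3})$
for $1\le i\le n+1$.

Condition on all $X_j$ with $j\notin\{1,\dots,n\}$, and put $\ell:=X_{n+1}$ and
$x_i:=X_i/\ell$. By (ii), applied on the events $\{X_{n+1}<R\}$, the conditional density
of $x$ on the convex set $\Omega:=\{0<x_1<\dots<x_n<1\}$ is proportional to $e^{-H}$, where
\[
 H(x)=H_0(x)+\sum_iw(x_i),\qquad H_0(x):=-\beta\sum_{i<j}\log(x_j-x_i),
\]
and
\[
 w'(t)=\beta\ell\;\pv\!\!\sum_{j\notin\{1,\dots,n\}}\frac1{X_j-\ell t}.
\]
The function $w$ is convex on $(0,1)$. Fix a value of the conditioning for which
$E\cap\{S_n\le\lambda\}$ has conditional probability at least $\delta$, and let
$A\subset\Omega$ be the corresponding set of vectors $x$. We have
\[
 \pv\int_{\R\setminus(0,\ell)}\frac{dy}{y-\ell t}=\log\frac t{1-t}.
\]
Comparing the sum in $w'$ with this integral by integration by parts, and using the
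bounds in $E$, we get
\begin{equation}\label{wprime}
 w'(t)=\beta n\log\frac t{1-t}+O\Big(\frac{n^{1/3}}{t(1-t)}\Big),\qquad0<t<1 .
\end{equation}
Define $\tilde\ell,\widetilde H,\tilde w,\widetilde A$ in the same way from $\widetilde P$
and $E\cap\{S_n\ge\tilde\lambda\}$. Then $\tilde w$ also satisfies \eqref{wprime}.

Let $x\in A$, $y\in\widetilde A$ and $z:=(x+y)/2$. Both $x_i$ and $y_i$ equal
$i/n+O(n^{-2/3})$, and $|x_i-y_i|\le2\min\{z_i,1-z_i\}$. Therefore
\[
 \frac{|x_i-y_i|}{z_i(1-z_i)}\le C\min\Big\{1,\frac{n^{1/3}}{\min\{i,n+1-i\}}\Big\}.
\]
By convexity and \eqref{wprime},
\begin{align*}
 \sum_i\big(w(x_i)-w(z_i)+\tilde w(y_i)-\tilde w(z_i)\big)
 &\ge\frac12\sum_i\big(w'(z_i)-\tilde w'(z_i)\big)(x_i-y_i)\\
 &\ge-Cn^{2/3}\log n .
\end{align*}
Put $d_i:=\log\big((x_{i+1}-x_i)/(y_{i+1}-y_i)\big)$. Every term of $H_0$ is convex.
Keeping only the nearest neighbors, we find
\[
 H_0(x)+H_0(y)-2H_0(z)\ge2\beta\sum_{i<n}\log\cosh(d_i/2).
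\]
The values of $S_n$ for the two configurations differ by at least
$\tilde\lambda-\lambda$. Since $f$ is bounded and Lipschitz and $\ell/\tilde\ell\to1$,
this forces $\sum_i\min\{1,|d_i|\}\ge cn$. Hence $\sum_i\log\cosh(d_i/2)\ge c'n$.
Altogether, for some $c''>0$ and all large $n$,
\[
 H(x)+\widetilde H(y)\ge H(z)+\widetilde H(z)+c''n\qquad(x\in A,\ y\in\widetilde A).
\]
The Pr\'ekopa--Leindler and Cauchy--Schwarz inequalities now give
\[
 \int_Ae^{-H}\int_{\widetilde A}e^{-\widetilde H}
 \le e^{-c''n}\Big(\int_\Omega e^{-(H+\widetilde H)/2}\Big)^2
 \le e^{-c''n}\int_\Omega e^{-H}\int_\Omega e^{-\widetilde H}.
\]
Thus $\delta^2\le e^{-c''n}$, which is false for large $n$.
\end{proof}

\end{document}
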